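\documentclass[centertags]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\title{Groups of homeomorphisms of manifolds: Lattices and their projective factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\Gal}{\mathcal G}
\newcommand{\Hs}{\mathcal H}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}

\begin{document}
\maketitle

\begin{abstract}
Farb and Franks compared groups of homeomorphisms of one-manifolds with
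discrete subgroups of Lie groups, and asked for results in higher
dimensions. We consider lattices acting by homeomorphisms in any
dimension. Cannon and Thurston found lattices in $\PSL(2,\C)$ whose action
on the two-sphere is a factor of an action on the circle. Our main result
is that this never happens in higher rank: if an irreducible higher-rank
lattice acts on a compact manifold $M$, with a continuous equivariant map
to a flag manifold $G/Q$, then $\dim M\ge\dim G/Q$. When $G$ is split the
map is a cohomology fibration, and in equal dimensions it is an acyclic map
followed by a finite covering.
\end{abstract}

\section{Introduction}

A lattice in a semisimple Lie group $G$ comes with actions on the flag
manifolds $G/Q$, where $Q$ is a parabolic subgroup. In this paper we ask
which actions by homeomorphisms can have one of these as a factor.

Farb and Franks \cite{FF} showed that the rigidity of nilpotent groups of
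$C^2$ diffeomorphisms of the circle disappears in class $C^1$, and they
posed the problem of passing to manifolds of higher dimension. For lattices
of higher rank, rigidity on the circle survives all the way down to class
$C^0$, by work of Witte \cite{Wi}, Ghys \cite{Gh} and Deroin--Hurtado
\cite{DH}. In higher dimensions there is the following theorem of
Brown--Fisher--Hurtado \cite{BFH1,BFH2} and Brown--Rodriguez Hertz--Wang
\cite{BRW2}.

\begin{theorem}
\label{thm:smooth}
Let $n\ge3$ and $r>1$. Suppose that a lattice in $\SL(n,\R)$ acts by $C^r$
diffeomorphisms, with infinite image, on a closed connected manifold $M$.
Then $\dim M\ge n-1$. If equality holds, then a subgroup of index at most
two acts in the standard way on $S^{n-1}$ or $\R P^{n-1}$, up to conjugacy.
\end{theorem}

\noindent
{\bf Remark. } The proof depends on Lyapunov exponents, which a
homeomorphism does not have. For homeomorphisms, Smith theory gives
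dimension bounds for groups with enough torsion (see \cite{BV}), but these
bounds are lost on passing to a subgroup of finite index.
\bigskip

Throughout, $G$ is a connected semisimple Lie group with finite center, no
compact factors and real rank at least two, and $\Gamma$ is an irreducible
lattice in $G$, cocompact or not. By an {\em extension} of $G/Q$ we mean a
nonempty compact Euclidean neighborhood retract (ENR) $M$, an action of
$\Gamma$ on $M$ by homeomorphisms, and a continuous equivariant map
$\pi:M\to G/Q$. Compact topological manifolds, with or without boundary,
and finite complexes are ENRs. The map $\pi$ is always onto, because
$\Gamma$ acts minimally on $G/Q$ \cite[Lemma 8.5]{Mo}.

The continuous factors of $G/Q$ were determined by Dani \cite{Da}.
Extensions are harder to control, since a continuous map can raise
dimension. If $\Lambda<\PSL(2,\C)$ is the fundamental group of a closed
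hyperbolic three-manifold that fibers over the circle, then $\Lambda$ acts
on $S^1$, and there is an equivariant Peano curve $S^1\to\C P^1$ \cite{CT}.
Fisher \cite[Question 7.11]{Fi} raised the question of equivariant
space-filling maps in higher rank, for the linear action on a torus. Our
main result settles the corresponding question for every flag manifold and
every lattice, with the sharp bound.

\begin{theorem}
\label{thm:dimension}
If $\pi:M\to G/Q$ is an extension, then $\dim M\ge\dim G/Q$.
\end{theorem}

The reason is that $\pi$ behaves like a fiber bundle over almost every
point. Cohomology will always mean \v Cech cohomology.

\begin{theorem}
\label{thm:generic}
Let $\pi:M\to G/Q$ be an extension and let $k$ be a field. There is a
finite-dimensional graded vector space $E$ with
$H^*(\pi^{-1}(y);k)\cong E$ for almost every $y\in G/Q$. It vanishes in
degrees greater than $\dim M-\dim G/Q$, and
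\[
\chi(M)=\chi(G/Q)\,\chi(E).
\]
\end{theorem}

This gives obstructions in every dimension. For instance, when $n\ge3$ no
action of a lattice in $\SL(n,\C)$ on an even-dimensional sphere has
$\C P^{n-1}$ as a factor.

When $G$ is split over $\R$, as $\SL(n,\R)$ and $\Sp(2n,\R)$ are, there are
no exceptional fibers at all.

\begin{theorem}
\label{thm:fibration}
Suppose that $G$ is split and that $\pi:M\to G/Q$ is an extension. Then for
every field $k$ and every $j$, the Leray sheaf $R^j\pi_*k$ is locally
constant of finite rank.
\end{theorem}

In the smallest possible dimension we obtain a structure theorem. Call a
compact space {\em acyclic} if it has the integral cohomology of a point.

\begin{theorem}
\label{thm:critical}
Suppose that $G$ is split and that $\pi:M\to G/Q$ is an extension with
$\dim M=\dim G/Q$. Then $\pi=c\circ\pi'$, where $c:Y\to G/Q$ is an
equivariant finite covering and $\pi':M\to Y$ is an equivariant surjection
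all of whose fibers are acyclic. In particular
$H^*(M;\Z)\cong H^*(Y;\Z)$.
\end{theorem}

Thus for actions with a projective factor we have the following $C^0$
version of Theorem \ref{thm:smooth}.

\begin{cor}
\label{cor:sln}
Let $n\ge3$. Suppose that a lattice in $\SL(n,\R)$ acts by homeomorphisms
on a closed connected manifold $M$, with a continuous equivariant map to a
flag manifold of $\R^n$ other than a point. Then $\dim M\ge n-1$. If
equality holds, then $M$ maps equivariantly, with acyclic fibers, onto
$\R P^{n-1}$, its dual, or the double cover of one of these. For $n=3$ the
surface $M$ is then $S^2$ or $\R P^2$.
\end{cor}

None of the hypotheses in Theorem \ref{thm:dimension} can be dropped. The
Cannon--Thurston map is a counterexample in rank one, and the product of
two such maps is a counterexample for a reducible lattice. Some local
assumption on $M$ is needed, since every action of a countable group on a
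compact metric space is a factor of an action on a totally disconnected
one. Finally, the map $\pi'$ in Theorem \ref{thm:critical} need not be
injective, since one can blow up an orbit in the manner of Denjoy
\cite{CINS}.

We do not prove Zimmer's conjecture for homeomorphisms, because the
projective factor is assumed to exist. The main open problem is whether an
action on a manifold of small dimension that preserves no probability
measure must have such a factor. On the circle this follows from
\cite{Gh}, and in general only measurable factors are known
\cite{NZ,BRW1}. We also do not know whether Theorem \ref{thm:fibration}
holds for groups that are not split.

\bigskip
\noindent
{\bf Perturbations. } Connell, Islam, Nguyen and Spatzier
\cite[Theorem 1.1]{CINS} proved the following for $G$ linear and $\Gamma$
cocompact. Every action on $G/Q$ that is $C^0$ close enough to the standard
one is semiconjugate to it, by a map close to the identity. Our results
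identify what such a map can collapse.

\begin{cor}
\label{cor:perturb}
If $G$ is also split, then every fiber of this semiconjugacy is an acyclic
continuum.
\end{cor}

\noindent
{\bf Sources of the method. } Applying Moore's ergodicity theorem along the
rank-one fibers of the full flag manifold is Ghys's idea \cite{Gh}. He uses
the cyclic order of the circle. We replace it by the rank function of
persistent homology \cite{CEH,CDGO}. Lemma \ref{lem:finite} is the
classical finiteness property of locally contractible spaces. The operators
$I_s$ below are the intertwining functors of \cite{BB}, and the gallery
spaces are those of Bott and Samelson.

\section{Constructions}

In this section we show how to make new extensions from a given one. This
will let us reduce all of the theorems to one statement, about the spheres
that rule the full flag manifold.

Fix a field $k$, which is the coefficient field unless another is shown. We
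use the continuity of \v Cech cohomology: the cohomology of a decreasing
intersection of compact spaces is the direct limit of their cohomologies.
We also use the elementary theory of sheaves on locally compact spaces, as
in \cite[Chapter II]{KS}. A {\em complex} is an object of the bounded
derived category of sheaves of $k$-vector spaces. For an extension $\pi$
and a locally closed set $C\subset G/Q$, proper base change gives
\begin{equation}
\label{eq:base}
H^*_c(C;R\pi_*k)=H^*_c(\pi^{-1}(C)).
\end{equation}
A complex is {\em locally constant on} a submanifold if the restrictions of
its cohomology sheaves are locally constant. If two terms of a
distinguished triangle have this property, then so does the third.

\subsection{An elementary observation}

\begin{lem}
\label{lem:pullback}
Let $\pi:M\to G/Q$ be an extension. Let $X$ be a compact manifold, possibly
with boundary, with a smooth action of $G$ and a smooth $G$-map to $G/Q$.
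Then the fiber product $M\times_{G/Q}X$ is a compact ENR on which $\Gamma$
acts.
\end{lem}

\begin{proof}
Since $G$ is transitive on $G/Q$, the map $X\to G/Q$ is a fiber bundle with
a compact manifold as fiber. So the fiber product is such a bundle over
$M$. It is therefore compact, metrizable, finite-dimensional and locally
contractible, and these properties characterize compact ENRs. The group
$\Gamma$ acts diagonally.
\end{proof}

Let $P\subset Q$ be a minimal parabolic subgroup, let $\B=G/P$, and let
$o\in\B$ be the base point. Taking $X=\B$ in the lemma turns an extension
of $G/Q$ into an extension of $\B$ with the same fibers. Its Leray sheaves
are the pullbacks of the original ones.

\subsection{Spheres and galleries}
\label{section:galleries}

We recall some standard structure theory; see \cite[Chapter VII]{Kn},
\cite{DKV} and \cite[\S2]{Mi}. Let $\mathfrak a$ be a maximal split abelian
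subalgebra of the Lie algebra of $P$, with the roots ordered so that $P$
contains the positive root groups. Let $s$ be a simple reflection in the
Weyl group, with simple root $\alpha$, and let $P_s\supset P$ be the
corresponding parabolic subgroup.

The fibers of $\B\to G/P_s$ are spheres of dimension
$m_s=\dim\mathfrak g_\alpha+\dim\mathfrak g_{2\alpha}$. We call them
{\em $s$-spheres}, and we write $S_s(x)$ for the one through $x$. If $G$ is
split they are circles.

A {\em gallery} of type $(s_1,\dots,s_l)$ from $x$ is a sequence
$x=x_0,x_1,\dots,x_l$ with $x_i\in S_{s_i}(x_{i-1})$. These galleries form
an iterated sphere bundle $\Gal$, with an endpoint map $e:\Gal\to\B$. Let
$\Gal^\circ$ be the open set where $x_i\ne x_{i-1}$ for all $i$. The Bruhat
decomposition gives the following facts, where $x=gP$.

\begin{enumerate}
\item[(B1)] If $w=s_1\cdots s_l$ is a reduced word, then $e$ maps
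$\Gal^\circ$ diffeomorphically onto the cell $C_w(x)=gPwP/P$, which has
dimension $m_{s_1}+\dots+m_{s_l}$.
\item[(B2)] If $w$ is the longest element, then $C_w(x)$ is open. As $x$
varies these open cells cover $\B$.
\item[(B3)] Let $w$ run over the shortest representatives of the cosets of
the Weyl group of $Q$. Then the cells $C_w(x)$ project diffeomorphically
onto the cells of a cell decomposition of $G/Q$.
\end{enumerate}

\subsection{Integrating along spheres}

\begin{defn}
Let $\T$ be the smallest class of complexes on $\B$ that contains
$R\pi_*k$ for every extension $\pi$ of $\B$ and is closed under
isomorphisms, shifts and cones.
\end{defn}

\begin{lem}
\label{lem:kernel}
Let $X$ be a compact manifold, possibly with boundary, with a smooth action
of $G$ and two smooth $G$-maps $q,q':X\to\B$. Let $X_0\subset X$ be an
invariant compact submanifold. If $F\in\T$, then $\T$ contains the complex
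\[
R\big(q|_{X\setminus X_0}\big)_!\,\big(q'|_{X\setminus X_0}\big)^*F .
\]
\end{lem}

\begin{proof}
Suppose first that $X_0$ is empty. The functor $Rq_*q'^*$ preserves shifts
and cones, so we may assume that $F=R\pi_*k$. Form $M'=M\times_\B X$ using
$q'$, and map it to $\B$ using $q$. By Lemma \ref{lem:pullback} this is an
extension $\pi':M'\to\B$. By proper base change $Rq_*q'^*F=R\pi'_*k$.

In general, the complex in the statement forms a distinguished triangle
with the complexes given by $X$ and by $X_0$.
\end{proof}

Apply the lemma with $X=\B\times_{G/P_s}\B$ and with $X_0$ the diagonal. We
get an operator $I_s$ that preserves $\T$, with stalks
\[
(I_sF)_x=R\Gamma_c\big(S_s(x)\setminus\{x\};F\big).
\]
By base change, the stalk of $I_{s_1}\cdots I_{s_l}F$ at $x$ is
$R\Gamma_c(\Gal^\circ;e^*F)$. So for a reduced word $w=s_1\cdots s_l$, fact
(B1) gives
\begin{equation}
\label{eq:cell}
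(I_{s_1}\cdots I_{s_l}F)_x=R\Gamma_c\big(C_w(x);F\big).
\end{equation}

\section{Restrictions on extensions}

The goal of this section is to show that every complex in $\T$ is locally
constant on almost every $s$-sphere. We first explain the idea.

Take a growing family of balls in an $s$-sphere, and record the ranks of
the restriction maps between the cohomologies of their preimages in $M$.
Because the rank of $G$ is at least two, there is a flow that fixes the
sphere pointwise and contracts a neighborhood onto it. For almost every
sphere, elements of $\Gamma$ imitate this flow. They let us compare the
balls with fixed thick sets, where the ranks are finite because $M$ is an
ENR. The same comparison shows that the rank depends essentially only on
the ratio of the two radii. An inequality from linear algebra then makes it
a convex function of the logarithm of this ratio. As it takes integer
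values, it must be constant.

Fix an extension $\pi:M\to\B$ and a degree $j$. For a compact set
$C\subset\B$ write
\[
H(C)=H^j(\pi^{-1}(C)).
\]
Each $\gamma\in\Gamma$ gives isomorphisms $H(\gamma C)\cong H(C)$ that
commute with restriction.

\subsection{A finiteness lemma}

\begin{lem}
\label{lem:finite}
Let $K,C'\subset\B$ be compact, with $K\subset\Int C'$. Then the
restriction $H(C')\to H(K)$ has finite rank. Moreover $K$ has a compact
neighborhood $C\subset\Int C'$ such that $H(C')\to H(C)$ has the same rank.
\end{lem}

\begin{proof}
Embed $M$ in a Euclidean space, with a retraction $r$ of an open
neighborhood onto $M$. The open set $r^{-1}(\pi^{-1}(\Int C'))$ contains
the compact set $\pi^{-1}(K)$. So it contains a finite union of cubes $\Pi$
with $\pi^{-1}(K)\subset\Pi$. The inclusion
$\pi^{-1}(K)\to\pi^{-1}(C')$ factors through $r|_\Pi$, which proves the
first assertion.

Now choose a compact neighborhood $C_0\subset\Int C'$ of $K$. The image of
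$H(C')$ in $H(C_0)$ is finite-dimensional. By continuity, those of its
elements that vanish on $K$ all vanish on some smaller compact neighborhood
$C$.
\end{proof}

\subsection{Ranks and the diagonal flow}

Fix a simple reflection $s$, with root $\alpha$, and let $S=S_s(o)$. Write
$P_s=LN$, where $L$ is the centralizer of $\ker\alpha\subset\mathfrak a$
and $N$ is the unipotent radical. Let $V$ be the unipotent radical of the
opposite parabolic subgroup. The group $L$ is transitive on $S$, and
$(v,y)\mapsto vy$ is an open embedding of $V\times S$ in $\B$.

Choose $A_0\in\mathfrak a$ on which $\alpha$ vanishes and all other simple
roots are positive, and put $a_t=\exp(tA_0)$. Since the rank is at least
two, $A_0\ne0$. The group $\{a_t\}$ is central in $L$ and fixes $S$
pointwise. As $t\to+\infty$,
\[
a_tva_{-t}\to1\quad(v\in V),\qquad a_{-t}na_t\to1\quad(n\in N),
\]
uniformly on compact sets.

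\begin{defn}
An element $g\in G$ is {\em generic} (for $s$) if for every $h\in G$ there
are $\gamma_i\in\Gamma$ and $t_i\to+\infty$ with
$\gamma_i\,g\,a_{t_i}\to h$. In that case we also call the $s$-sphere $gS$
generic. A point $x\in\B$ is generic if $S_s(x)$ is generic for every
simple reflection $s$.
\end{defn}

Moore's theorem \cite[Theorem 2.2.6]{Zi} says that every closed noncompact
subgroup of $G$ acts ergodically on $\Gamma\backslash G$. Applied to
$\{a_t\}$, it shows that almost every $g$ is generic. The set of generic
elements is invariant under right multiplication by $L$, which commutes
with $a_t$, and by $N$, since $a_{-t}na_t\to1$. So genericity of $g$
depends only on the sphere $gS$, and almost every point of $\B$ is generic.

Let $U=\exp(\mathfrak g_{-\alpha}\oplus\mathfrak g_{-2\alpha})\subset L$.
The map $u\mapsto uo$ identifies $U$ with the complement of a point in $S$.
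Choose $A_1\in\mathfrak a$ with $\alpha(A_1)=-1$, and put
$b_\sigma=\exp(\sigma A_1)\in L$. In exponential coordinates on $Uo$, the
element $b_\sigma$ multiplies the two root spaces by $e^\sigma$ and
$e^{2\sigma}$.

Call a nonempty compact set $D\subset Uo$ {\em admissible} if
$D\subset\Int_S(b_\sigma D)$ for all $\sigma>0$. Fix such a set and put
$D_\sigma=b_\sigma D$. Then
\begin{equation}
\label{eq:nested}
D_\sigma=\bigcap_{\tau>\sigma}D_\tau
\qquad\text{and}\qquad
\bigcap_{\sigma}D_\sigma=\{o\}.
\end{equation}
For $g\in G$ and $\sigma<\tau$ define
\[
r_g(\sigma,\tau)=\rank\big(H(gD_\tau)\to H(gD_\sigma)\big).
\]
This could be infinite, since $gD_\tau$ is not a neighborhood of
$gD_\sigma$ in $\B$.

\begin{lem}
\label{lem:compare}
Suppose that $g$ is generic, that $h\in G$, and that $\sigma<\tau<\tau'$.
Then $r_g(\sigma,\tau')$ is finite, and
\[
r_g(\sigma,\tau')\le r_h(\sigma,\tau).
\]
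\end{lem}

\begin{proof}
The set $W=V\cdot\Int_S D_{\tau'}$ is open in $\B$ and contains $D_\tau$.
Choose compact sets $C',C''$ with
\[
D_\tau\subset\Int C',\qquad C'\subset\Int C'',\qquad C''\subset W.
\]
Let $d$ be the rank of $H(hC')\to H(hD_\sigma)$. It is finite by Lemma
\ref{lem:finite}. The map factors through $H(hD_\tau)$, so
$d\le r_h(\sigma,\tau)$. By the same lemma, $D_\sigma$ has a compact
neighborhood $C\subset\Int C'$ such that $H(hC')\to H(hC)$ has rank $d$. We
will show that $r_g(\sigma,\tau')\le d$.

Let $O$ be any compact neighborhood of $D_{\tau'}$ in $\B$. Choose
$\gamma_i\in\Gamma$ and $t_i\to+\infty$ such that
$h_i=\gamma_iga_{t_i}$ tends to $h$. Since $a_t$ fixes $S$ pointwise, for
large $i$ we have
\[
\gamma_igD_\sigma=h_iD_\sigma\subset hC .
\]
On the other hand, $C''\subset K\cdot D_{\tau'}$ for some compact
$K\subset V$. Hence $a_tC''\subset O$ for large $t$, and for large $i$ we
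have
\[
hC'\subset h_iC''\subset h_ia_{-t_i}O=\gamma_igO .
\]
So for large $i$ the restriction $H(\gamma_igO)\to H(\gamma_igD_\sigma)$
factors through $H(hC')\to H(hC)$. Translating by $\gamma_i^{-1}$, we find
that $H(gO)\to H(gD_\sigma)$ has rank at most $d$.

By continuity, the image of $H(gD_{\tau'})$ in $H(gD_\sigma)$ is the
directed union of the images of the spaces $H(gO)$. So it too has dimension
at most $d$.
\end{proof}

\begin{lem}
\label{lem:constant}
If $g$ is generic and $D$ is admissible, then the restriction
$H(gD)\to H(\{go\})$ is an isomorphism. The dimension of these spaces is
finite, and is the same for all generic $g$.
\end{lem}

\begin{proof}
Write $r=r_g$, and put $\rho(\ell)=r(0,\ell)$ for $\ell>0$. This is a
nonincreasing function with values in the nonnegative integers. Since
$gb_\theta D_\sigma=gD_{\sigma+\theta}$, Lemma \ref{lem:compare} with
$h=gb_\theta$ gives
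\[
r(\sigma,\sigma+\ell')\le r(\sigma+\theta,\sigma+\theta+\ell)
\qquad\text{for all $\sigma,\theta$ and $0<\ell<\ell'$.}
\]
Using this twice, we obtain
\begin{equation}
\label{eq:sandwich}
\rho(\ell_2)\le r(\sigma,\sigma+\ell)\le\rho(\ell_1)
\qquad\text{for all $\sigma$ and $0<\ell_1<\ell<\ell_2$.}
\end{equation}

Next, for $\sigma_1<\sigma_2<\sigma_3<\sigma_4$ we have the Frobenius
inequality
\begin{equation}
\label{eq:frobenius}
r(\sigma_2,\sigma_3)-r(\sigma_1,\sigma_3)\ \ge\
r(\sigma_2,\sigma_4)-r(\sigma_1,\sigma_4).
\end{equation}
Indeed, let $K$ be the kernel of $H(gD_{\sigma_2})\to H(gD_{\sigma_1})$.
The left side is the dimension of the intersection of $K$ with the image of
$H(gD_{\sigma_3})$. The right side is the dimension of its intersection
with the smaller image of $H(gD_{\sigma_4})$.

We claim that $\rho$ is constant. Fix $\ell_0>0$. For small $\delta>0$ the
function $\rho$ has a constant value $\rho^-$ on $[\ell_0-4\delta,\ell_0)$
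and a constant value $\rho^+\le\rho^-$ on $(\ell_0,\ell_0+2\delta]$. Choose
the $\sigma_i$ so that
\[
\sigma_2-\sigma_1=\sigma_4-\sigma_3=2\delta,\qquad
\sigma_3-\sigma_2=\ell_0-3\delta .
\]
The four intervals in (\ref{eq:frobenius}) have lengths $\ell_0-3\delta$,
$\ell_0-\delta$, $\ell_0-\delta$ and $\ell_0+\delta$. By
(\ref{eq:sandwich}) the inequality reads $0\ge\rho^--\rho^+$. Hence $\rho$
is continuous at $\ell_0$, and the claim follows.

Let $d$ be the value of $\rho$. By (\ref{eq:sandwich}) we have
$r(\sigma,\tau)=d$ whenever $\sigma<\tau$. By (\ref{eq:nested}) and
continuity, $H(gD_\sigma)$ is the increasing union of the images of the
spaces $H(gD_\tau)$ as $\tau$ decreases to $\sigma$. All these images have
dimension $d$. So $H(gD_\sigma)$ has dimension $d$ for every $\sigma$, and
all the restriction maps between these spaces are isomorphisms. Their
direct limit as $\sigma\to-\infty$ is $H(\{go\})$.

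Finally, if $g$ and $h$ are both generic, Lemma \ref{lem:compare} applies
in both directions. So they give the same number $d$.
\end{proof}

\begin{prop}
\label{prop:generic}
Every $F\in\T$ is locally constant on every generic $s$-sphere.
\end{prop}

\begin{proof}
The property is preserved by shifts and cones, so we may assume that
$F=R\pi_*k$. Let $D\subset Uo$ be a round ball about $o$ in exponential
coordinates, with the two root spaces orthogonal. The vector field
generating $b_\sigma$ points strictly outward along $\partial D$. The same
is true along the boundary of $u^{-1}D$ for all $u$ in a neighborhood $U_0$
of the identity in $U$. So all these sets $u^{-1}D$ are admissible. We may
assume that $U_0o\subset D$.

Let $g$ be generic and let $u\in U_0$. Then $gu$ is generic. Lemma
\ref{lem:constant}, applied to $gu$ and $u^{-1}D$, shows that
\[
H(gD)\longrightarrow H(\{guo\})
\]
is an isomorphism. The target is the stalk of $R^j\pi_*k$ at $guo$. So
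restriction defines an isomorphism from the constant sheaf with stalk
$H(gD)$ to $R^j\pi_*k$, over the neighborhood $gU_0o$ of $go$ in $gS$.
Replacing $g$ by $gl$ with $l\in L$, we can reach every point of $gS$.
\end{proof}

\begin{lem}
\label{lem:shift}
Let $F\in\T$ and let $x\in\B$ be generic. For any simple reflections
$s_1,\dots,s_l$, and with $m=m_{s_1}+\dots+m_{s_l}$, we have
\[
H^{j+m}\big((I_{s_1}\cdots I_{s_l}F)_x\big)\cong H^j(F_x)
\qquad\text{for all $j$.}
\]
\end{lem}

\begin{proof}
Since each $I_s$ preserves $\T$, it suffices to treat $l=1$. By Proposition
\ref{prop:generic} the cohomology sheaves of $F$ are locally constant on
the connected space $S_s(x)$. So on $S_s(x)\setminus\{x\}\cong\R^{m_s}$
they are constant, with stalks $H^j(F_x)$. The compactly supported
cohomology of a constant sheaf on $\R^{m_s}$ is one copy of its stalk, in
degree $m_s$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:dimension} and \ref{thm:generic}}

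\begin{proof}
Let $\pi:M\to G/Q$ be an extension, and let $F\in\T$ be the pullback of
$R\pi_*k$ to $\B$. Let $x\in\B$ be generic, with image $y\in G/Q$. Almost
every $y$ arises in this way. Put
\[
E=H^*(F_x)=H^*(\pi^{-1}(y)).
\]
By Lemma \ref{lem:constant}, the dimension of each $E^j$ is finite and does
not depend on $x$. Since $\pi$ is onto, $E^0\ne0$.

Let $C\subset G/Q$ be one of the cells in (B3), the image of $C_w(x)$.
Combining (\ref{eq:base}), (\ref{eq:cell}) and Lemma \ref{lem:shift}, we
get
\begin{equation}
\label{eq:product}
H_c^{j+\dim C}(\pi^{-1}(C))\cong H^{j+\dim C}_c\big(C_w(x);F\big)\cong E^j
\qquad\text{for all $j$.}
\end{equation}

Take $C$ to be the open cell. Then $\pi^{-1}(C)$ is open in $M$, so its
compactly supported cohomology vanishes in degrees above $\dim M$. Hence
$E^j=0$ when $j>\dim M-\dim G/Q$. As $E^0\ne0$, we conclude that
$\dim M\ge\dim G/Q$.

Finally, filter $M$ by the preimages of the skeleta of $G/Q$. The compactly
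supported Euler characteristic is additive, so (\ref{eq:product}) gives
\[
\chi(M)=\sum_C(-1)^{\dim C}\chi(E)=\chi(G/Q)\,\chi(E).\qedhere
\]
\end{proof}

\section{Split groups}

In this section $G$ is split, so that every $s$-sphere is a circle. We use
this to pass from almost every fiber to every fiber. We write $F_x=0$ when
the stalk has no cohomology.

\subsection{A vanishing criterion}

\begin{lem}
\label{lem:circle}
Let $F$ be a complex on a circle $S$. If $F_y=0$ for a dense set of points
$y$ and $H^*(S;F)=0$, then $F=0$.
\end{lem}

\begin{proof}
Let $z\in S$. Any class in $H^*(F_z)$ is the restriction of a class on a
closed arc $J$ that contains $z$ in its interior. We may shrink $J$ so that
$F$ vanishes at both endpoints. If $J'$ is the complementary closed arc,
the Mayer--Vietoris sequence gives
\[
H^*(J;F)\oplus H^*(J';F)\cong H^*(S;F)=0.\qedhere
\]
\end{proof}

\begin{prop}
\label{prop:vanish}
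If $F\in\T$ and $F_x=0$ for almost every $x\in\B$, then $F=0$.
\end{prop}

\begin{proof}
Let $\mathcal F$ be the family of all complexes $I_{s_1}\cdots I_{s_l}F$
with $l\ge0$, the words being arbitrary. Let $Z$ be the set of points at
which every member of $\mathcal F$ vanishes. By Lemma \ref{lem:shift}, $Z$
has full measure.

We claim that if $Z\cap S$ is dense in an $s$-sphere $S$, then
$S\subset Z$. Let $F'\in\mathcal F$ and choose $y\in Z\cap S$. Both $F'_y$
and $(I_sF')_y=R\Gamma_c(S\setminus\{y\};F')$ vanish, so $H^*(S;F')=0$.
Lemma \ref{lem:circle} shows that $F'$ vanishes on $S$, proving the claim.

Now let $x\in\B$ be arbitrary, and let $s_1\cdots s_l$ be a reduced word
for the longest element. Let $\Gal_i$ be the manifold of galleries from $x$
of type $(s_1,\dots,s_i)$. We show by downward induction on $i$ that almost
every gallery in $\Gal_i$ ends in $Z$.

For $i=l$ this follows from (B1) and (B2), since $\Gal_l^\circ$ has full
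measure in $\Gal_l$. Suppose that it holds for some $i\ge1$. Apply Fubini's
theorem to the circle bundle $\Gal_i\to\Gal_{i-1}$. For almost every
gallery in $\Gal_{i-1}$, almost every point of $S_{s_i}(x_{i-1})$ lies in
$Z$. By the claim, $x_{i-1}\in Z$.

The case $i=0$ says that $x\in Z$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fibration}}

We first remove the word ``generic'' from Proposition \ref{prop:generic}.

\begin{lem}
\label{lem:all}
Every $F\in\T$ is locally constant on every $s$-sphere.
\end{lem}

\begin{proof}
Let $X$ be the space of triples $(x,\omega,y)$, where $x\in\B$, $\omega$ is
an orientation of the circle $S_s(x)$, and $y$ is a point of the closed
interval obtained by cutting this circle at $x$. This is an interval bundle
over a double cover of $\B$, and $G$ acts smoothly on it. Let
$q(x,\omega,y)=x$, and let $q'(x,\omega,y)$ be the image of $y$ in
$S_s(x)$. Let $X_0$ be the set of triples in which $y$ is the terminal
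endpoint for $\omega$. Lemma \ref{lem:kernel} gives a complex $F'\in\T$.

Identify an $s$-sphere $S$ with $\R/\Z$, and pull $F$ back to $\R$. For an
interval $J\subset\R$ write $h(J)$ for the compactly supported cohomology
of $J$ with coefficients in this pullback. At the image of $u\in\R$, the
stalk of $F'$ has cohomology
\[
h\big([u,u+1)\big)\oplus h\big((u-1,u]\big).
\]
A constant sheaf on a half-open interval has no compactly supported
cohomology. So by Proposition \ref{prop:generic}, $F'$ vanishes on every
generic $s$-sphere. By Proposition \ref{prop:vanish}, $F'=0$.

Now let $S$ be any $s$-sphere. We have shown that $h([u,u+1))=0$ for all
$u$. The long exact sequence of an open subset and its complement gives
$h([u,u+n))=0$ for every positive integer $n$. Passing to the direct limit,
$h([u,\infty))=0$. For $u<v$, the sequence of the closed subset
$[v,\infty)\subset[u,\infty)$ then gives $h([u,v))=0$. In the same way
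$h((u,v])=0$.

It follows that for $u\le z\le v$ both of the restrictions
\[
h([u,v])\longrightarrow h([z,v])\longrightarrow h(\{z\})
\]
are isomorphisms. So the cohomology sheaves of the pullback are constant on
$[u,v]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibration}]
The map $\B\to G/Q$ has local sections, so we may assume that $Q=P$. By
Lemma \ref{lem:all}, the sheaf $\Hs=R^j\pi_*k$ is locally constant on every
$s$-sphere, for every $s$.

Fix $x\in\B$, and let $\Gal_i$ be as in the proof of Proposition
\ref{prop:vanish}, with endpoint maps $e_i$. We show by induction that
$e_i^*\Hs$ is locally constant. This is clear for the point $\Gal_0$. The
circle bundle $\Gal_i\to\Gal_{i-1}$ has the section $x_i=x_{i-1}$. The
sheaf $e_i^*\Hs$ is locally constant on each fiber, and by induction it is
locally constant along this section.

Each point of $\Gal_i$ has a neighborhood $Y\times J$, where $Y$ is open in
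$\Gal_{i-1}$, $J$ is a closed arc, and the section over $Y$ has the form
$Y\times\{z\}$. Let $p:Y\times J\to Y$ be the projection. The sheaf
$e_i^*\Hs$ is constant on each fiber of $p$. So proper base change shows
that $p^*p_*e_i^*\Hs\to e_i^*\Hs$ is an isomorphism on stalks. Restricting
to $Y\times\{z\}$, we see that $p_*e_i^*\Hs$ is locally constant. Hence so
is $e_i^*\Hs$, which completes the induction.

By (B1), $\Hs$ is locally constant on the open cell based at $x$. By (B2)
it is locally constant on $\B$. Its rank is finite by Theorem
\ref{thm:generic}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:critical} and the corollaries}

\begin{proof}[Proof of Theorem \ref{thm:critical}]
By Theorems \ref{thm:generic} and \ref{thm:fibration}, for every field $k$
we have $R^j\pi_*k=0$ when $j>0$, while $\pi_*k$ is locally constant of
some finite rank $d$. So every fiber of $\pi$ has exactly $d$ components.

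Let $O\subset G/Q$ be a connected open set over which $\pi_*k$ is constant.
For each $y\in O$, restriction identifies the algebra of locally constant
functions on $\pi^{-1}(O)$ with that on $\pi^{-1}(y)$, which is $k^d$. Its
primitive idempotents divide $\pi^{-1}(O)$ into $d$ open and closed sets.
Each of these meets every fiber over $O$ in exactly one component.

Hence the set $Y$ of components of fibers is a $d$-sheeted covering space
of $G/Q$, and the natural map $\pi':M\to Y$ is continuous. The group
$\Gamma$ permutes the components of fibers, so it acts on $Y$, and both
maps are equivariant.

A fiber of $\pi'$ has the cohomology of a point over $\Q$ and over every
$\Z/p$. By the universal coefficient theorem for compact spaces, its
integral cohomology in positive degrees is both torsion and torsion-free.
So the fiber is acyclic. The last assertion is the Vietoris--Begle theorem.
\end{proof}

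\begin{proof}[Proof of Corollary \ref{cor:sln}]
A flag manifold of $\R^n$ other than a point has dimension at least $n-1$.
Equality holds only for $\R P^{n-1}$ and its dual. Now apply Theorems
\ref{thm:dimension} and \ref{thm:critical}. The space $Y$ is connected
because $M$ is, so it is a projective space or its double cover. For the
last assertion, a closed surface is determined by its integral cohomology.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:perturb}]
The semiconjugacy is an extension $\pi:G/Q\to G/Q$, so Theorem
\ref{thm:critical} gives $\pi=c\circ\pi'$ with $Y$ connected. Being close
to the identity, $\pi$ is homotopic to it, and so is surjective on
fundamental groups. Hence the covering $c$ has one sheet, and the fibers of
$\pi$ are those of $\pi'$.
\end{proof}

\end{document}
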